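# Flexibility of near-symplectic forms, and singular Lefschetz pencils in every class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auroux, Donaldson and Katzarkov showed that a near-symplectic form, after a deformation, admits singular Lefschetz pencils with symplectic fibres of very large degree. We show that, when the zero set is non-empty, every homology class satisfying the obvious necessary conditions is the fibre class of such a pencil. For an integral form, degree one is attained after a deformation fixing the cohomology class and the zero set. The main step is an h-principle: near-symplectic forms with non-empty zero set are classified up to deformation by homotopy data.

## 1. Introduction

Let $X$ be a closed connected oriented 4-manifold. A 2-form $\omega$ is *near-positive* if $\omega^2>0$ outside its zero set $Z(\omega)$ and, at each zero, the image of $\nabla\omega$ is a positive definite 3-plane in $\Lambda^2$. It is *near-symplectic* if it is also closed.

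A *deformation* is a smooth path of near-symplectic forms, so the zero set moves by an isotopy. It is *exact* if the cohomology class is constant. We write $\omega\approx\omega'$ for forms joined by an exact deformation. A *pencil* is a singular Lefschetz pencil in the sense of [ADK], possibly with no base points.

### Known results

The main theorem of [ADK] says that a 1-manifold $Z\subset X$ is the zero set of a near-symplectic form if and only if it is the fold locus of a pencil for which some cohomology class is positive on all fibre components. More precisely:

* After a small deformation of $\omega$, there are pencils with fold locus $Z(\omega)$ whose fibres are symplectic and dual to certain large multiples of $[\omega]$ [ADK, Theorem 2].
* A pencil $f$ satisfying the cohomological condition determines a deformation class of near-symplectic forms $\omega_f$, vanishing on the fold locus and positive on the fibres. If every fibre component contains a base point, $[\omega_f]$ can be taken dual to the fibre [ADK, Theorem 3 and the remark after it].

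Topological constructions of pencils followed [GK, B, L, AK]. The strongest I know is due to Baykur and Saeki [BS, Theorem 1.3]. If $Z(\omega)\neq\emptyset$, they obtain a pencil with fold locus $Z(\omega)$, connected fibres $F$, embedded and directed fold image, and $\omega([F])>0$. These constructions do not show that $\omega_f$ is deformation equivalent to $\omega$.

Perutz [P] and Taubes [T] showed how to change the number of zero circles. To my knowledge, no classification of deformation classes was known.

### New results

**Theorem A.** *Let $\omega$ be near-symplectic with zero set $Z\ne\emptyset$, and let $A\in H_2(X;\mathbb Z)$. The following are equivalent.*

1. *$A$ is not torsion, $A\cdot A\ge0$, and, in the case $b^+=1$, $\omega(A)>0$.*
2. *There is a pencil with fibre class $A$ and fold locus $Z$ whose fibres become symplectic after a deformation of $\omega$ with constant zero set.*

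*The pencil can be chosen so that all fibres are connected and $Z$ embeds as a family of parallel circles, across each of which the genus rises in the same direction. If $A$ is dual to a positive real multiple of $[\omega]$, the deformation can be chosen exact.*

So for integral $\omega$, every degree $k\geq1$ occurs. Unlike the deformation in [ADK], ours is not small, and I do not claim that the fibres are symplectic for the undeformed form.

The hypothesis $Z\neq\emptyset$ is necessary. By adjunction, $2[S^2\times pt]$ is not the fibre class of a symplectic Lefschetz fibration on $S^2\times S^2$.

**Theorem B.** *Let $\omega_0,\omega_1$ be near-symplectic forms with non-empty zero sets, whose classes lie in the same component of $\{a\in H^2(X;\mathbb R):a^2>0\}$. The following are equivalent.*

1. *They are joined by a deformation.*
2. *They are joined by a path of near-positive forms, not necessarily closed.*
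3. *A zero surface between them (§2) is spin bordant over $X$, relative to its boundary, to a union of cylinders running from $Z(\omega_0)$ to $Z(\omega_1)$.*

*If these conditions hold and $[\omega_0]=[\omega_1]$, then $\omega_0\approx\omega_1$.*

Applied to the forms $\omega_f$, this determines when two pencils with folds give the same deformation class, and when a given form lies in the class of a given pencil.

Recall that zero circles are *even* or *odd*, according to their local model. The number of even circles is congruent to $1-b_1+b^+$ mod 2 (Gompf; see [P]).

**Corollary C.** *Let $X$ be simply connected with $b^+>0$. Fix a component of the positive cone, and integers $e,o\geq0$ with $e+o>0$ and $e\equiv1+b^+$ mod 2. The near-symplectic forms in this component with $e$ even and $o$ odd circles form exactly one deformation class if $e>0$, and exactly two if $e=0$.*

The local model in §3 comes from Luttinger–Simpson and Perutz, and the existence of surgeries along arcs is due to Perutz [P]. What we need in addition is their uniqueness, and the fact that a composite of surgeries depends only on a spin bordism class. The scheme is modelled on Eliashberg's surgery of singularities [E].

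## 2. Preliminaries

A form is near-positive exactly when it vanishes on a 1-manifold $Z$ and locally satisfies
$$\omega^2\ge c\,\mathrm{dist}(\cdot,Z)^2\,\mathrm{vol},\qquad c>0.\tag{1}$$

A *self-dual path* is a path of non-zero closed forms that are self-dual for some smooth path of metrics. Conformal structures correspond to positive definite rank 3 subbundles of $\Lambda^2$, and those containing a given form make up a convex set [ADK, §7.2]. So being a self-dual path is a local condition, automatic where $\omega^2>0$. Near-symplectic forms are self-dual for suitable metrics.

Fix a metric and put $E=\Lambda^+$. If $\omega$ is near-positive, then $\omega^+$ is a transverse section of $E$ with zero set $Z(\omega)$.

The representation $SO(4)\to SO(\mathbb R^4\oplus\Lambda^+)$ lifts to $Spin(7)$. Hence $TX\oplus E$ has a canonical spin structure, as does $E\oplus E$. If $M\subset X\times[0,1]^k$ is the zero set of a transverse section of $E$, the isomorphism
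$$TM\oplus E\oplus E\cong TX\oplus E\oplus\mathbb R^k$$
gives $M$ a spin structure.

A *zero surface* between two transverse sections is the zero set of a homotopy that is transverse on $X\times[0,1]$. It is a spin cobordism *over $X$*, meaning that it comes with a map to $X$. Since sections form a vector space, any two zero surfaces between the same sections are spin bordant over $X$ relative to the boundary.

## 3. Two local lemmas

On $\mathbb R^4$ put $w=t+ix$, $\zeta=y+iz$, $r=|\zeta|$, and
$$\beta_1=dt\wedge dx+dy\wedge dz,\qquad \beta_2+i\beta_3=dw\wedge d\zeta,$$
$$\Omega=\mathrm{Re}(\zeta\,dw\wedge d\zeta)=y\beta_2-z\beta_3,\qquad\lambda=\tfrac12(y\,dz-z\,dy).$$
Let $I$ be the segment $[0,1]$ of the $t$-axis, and let $Z_0=\{t\in\{0,1\},\ \zeta=0\}$. Let $\mathcal G$ be the space of germs along $I$ of near-symplectic forms with zero set $Z_0$. Charts in §§3–6 preserve orientation.

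The first lemma is a logarithmic cut-off argument in the style of Gromov.

**Lemma 1.** *Let $\omega$ be near-symplectic, let $e$ be a chart around $I$, and let $\theta_\tau$, $\tau\in[0,1]$, be a path in $\mathcal G$ starting at $e^*\omega$. There is an exact deformation of $\omega$ with constant zero set, supported near $e(I)$, to a form whose germ is $\theta_1$.*

*The construction works in compact families, depends on a convex set of choices, and does nothing if the path is constant. The same holds for symplectic germs at a point.*

*Proof.* Let $\varrho=|(x,y,z)|$ and $d_0=\mathrm{dist}(\cdot,Z_0)$. Let $K$ be the homotopy operator for scaling $(x,y,z)$. A 2-form pulls back to zero on the $t$-axis, so $\theta_\tau=dK\theta_\tau$. Scaling does not increase $d_0$, so $|K\partial_\tau\theta_\tau|\le C\varrho\, d_0$.

In the primitive $K\theta_\tau$, substitute the function $\tau=u\chi(t)\psi(\varrho)$, where $u\in[0,1]$. Here $\chi$ is a fixed cut-off equal to 1 near $[0,1]$. The cut-off $\psi$ equals 1 near 0, is supported in $\varrho<\delta$, and satisfies $|\varrho\psi'|\le\delta$. The exterior derivative of the result is
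$$\theta_\tau+d\tau\wedge K\partial_\tau\theta_\tau=\theta_\tau+O(\delta d_0).$$
For small $\delta$ this satisfies (1). At a point, scale all four coordinates instead. ∎

A *membrane form* on $D\times\{r<R\}$, where $D\subset\mathbb C$ is open, is a form
$$\Omega+h\,dt\wedge dx+\epsilon\,d(h\lambda),\qquad h=h(w),\quad \epsilon>0,\quad\epsilon|dh|\le1 .$$
The maps $(w,\zeta)\mapsto(aw+b,a^{-1/2}\zeta)$ preserve the class of membrane forms. So does complex conjugation, which changes the sign of $h$.

Suppose a closed form $\omega$ on $X$ is a membrane form in some chart. Let $J\subset D$ be a point or a segment, and assume $\omega$ is near-symplectic outside $J\times0$. A *drawing* in a neighbourhood $N$ of $J$ is a function $h'$ on $D$ which has 0 as a regular value and equals $h$ outside a compact subset of $N$. Only its sign will matter.

**Lemma 2.** *If $N$ is thin enough, each drawing $h'$ determines a near-symplectic form $\omega[h']$ up to $\approx$. This form differs from $\omega$ by an exact form supported near $J\times0$. Its zero set in the chart is $\{h'=0\}\times0$. Near $N\times0$ it is a membrane form whose function is a positive multiple of $h'$. Moreover:*

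*(a) The construction works in compact families. In particular, isotopic drawings give the same result up to $\approx$.*

*(b) We have $\omega[h'][h'']\approx\omega[h'']$ if the second drawing is made in a thin enough neighbourhood of a point or segment of $N$. If $\omega$ is near-symplectic, then $\omega[h]\approx\omega$.*

*Proof.* Consider the forms
$$\omega(\mu,k)=\Omega+h\,dt\wedge dx+d\mu+d(k\lambda).$$
Here $\mu=\mu_1dt+\mu_2dx$. The functions $\mu_i$ and $k$ depend only on $(w,r)$, and $\mu$ and $k-\epsilon h$ have compact support. Define $H$ by $H\,dt\wedge dx=h\,dt\wedge dx+d_w\mu$.

The coefficient of $dy\wedge dz$ is $k+\frac r2k_r$. The mixed part is $\Omega+dr\wedge\mu_r+d_wk\wedge\lambda$. As a $2\times2$ matrix, it is $r$ times an orthogonal matrix plus two matrices of rank at most one. Therefore
$$\frac{\omega(\mu,k)^2}{2\,\mathrm{vol}}\ge H\left(k+\tfrac r2k_r\right)+r^2-r|\mu_r|-\tfrac r2\left(r+|\mu_r|\right)|d_wk|.\tag{2}$$

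Fix a compact convex neighbourhood $\Delta\subset D$ of $J$, and a small $\rho>0$. Call $\mu$ *small* if:

* it is supported in $\Delta\times\{r\le\rho\}$;
* it is independent of $r$ near $r=0$;
* $|\mu_r|\le cr$ for some $c<\frac12$.

Put $h_\mu=H|_{r=0}$.

*Choice of $k$.* Take a cut-off $\chi_1(w)$ equal to 1 near $\Delta$. Take non-increasing cut-offs $\chi_2(r)$ and $\chi_3(r)$ which fall from 1 to 0 on $[2\rho,3\rho]$ and $[\rho,2\rho]$ respectively. For $0<\epsilon'<\epsilon$ set
$$\kappa=\epsilon-(\epsilon-\epsilon')\chi_1\chi_2,\qquad k=\kappa h+\epsilon'\chi_3\,(h_\mu-h).$$
Then $\kappa_r\ge0$. Since $1-\chi_1$ is non-negative with bounded second derivatives, $|d\chi_1|^2\le C(1-\chi_1)$. Hence $|d_w\kappa|^2\le C\kappa$, with a constant independent of $\epsilon'$ and $\rho$.

The form is unchanged for $r\geq3\rho$. For $r\le3\rho$, outside $\Delta\times\{r\le2\rho\}$, the right side of (2) is at least
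$$\kappa h^2+\tfrac12r^2-\tfrac12r^2|h|\sqrt{C\kappa}\ \ge\ \tfrac12\kappa h^2+\tfrac12r^2-\tfrac18Cr^4 .$$
We fix $\rho$ so small that this is at least $\frac12\kappa h^2+\frac14r^2$.

On $\Delta\times\{r\le2\rho\}$, the function $k$ is $O(\epsilon')$ in $C^1$. The first term on the right of (2) equals $\epsilon'h_\mu^2$ near $r=0$ and is $O(\epsilon')$ elsewhere. The other terms sum to at least $(\frac12-O(\epsilon'))r^2$.

So for every small $\mu$ and all sufficiently small $\epsilon'$, the square is bounded below by a positive multiple of $h_\mu^2+r^2$. The form vanishes on $\{h_\mu=0\}\times0$. By (1) it is near-symplectic whenever 0 is a regular value of $h_\mu$.

*Choice of $\mu$.* Multiply the drawing by a positive function so that $|h'|\le1+\sup_\Delta|h|$ on $\Delta$. Fix a bump function $u_0$ of integral one, supported in the interior of $\Delta$, away from $N$ and from the zeros of $h$. Put
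$$u=h'-h-\Big(\int(h'-h)\Big)u_0 .$$
Bogovskiĭ's integral operator gives a smooth 1-form $\mu_0$ supported in $\Delta$ with
$$d\mu_0=u\,dt\wedge dx,\qquad|\mu_0(w)|\le C\int|u(w')|\,|w-w'|^{-1}.$$
If $N$ has small enough area, then $\mu=\chi(r)\mu_0$ is small for a fixed cut-off $\chi$, and $h_\mu$ is a positive multiple of $h'$.

*Definition and uniqueness.* Define $\omega[h']$ to be any near-symplectic form $\omega(\mu,k)$ such that $\mu$ is small, $h_\mu$ is a positive multiple of $h'$, and the zero set in the chart is $\{h'=0\}\times0$.

Since $(d(k\lambda))^2=0$, the square $\omega(\mu,k)^2$ is affine in $k$. So for fixed $\mu$ the allowed $k$ form a convex set. The allowed $\mu$ also form a convex set, and our formula for $k$ works over compact families. This proves uniqueness and (a).

A second, sufficiently thin redrawing replaces $(\mu,k)$ by $(\mu+\mu',k')$ with $\sup|\mu'_r|/r$ as small as we like. Then $\mu+\mu'$ is small. Also $\omega=\omega(0,\epsilon h)$. This proves (b). ∎

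By (b), the result of a sufficiently thin redrawing does not depend on $\Delta$, $\rho$ or $N$.

## 4. Bands

A *model germ* is a membrane germ in $\mathcal G$ with $h>0$ for $0<t<1$. Model germs form a contractible set.

A *band* $B$ for a near-symplectic form $\omega$ is a chart $e$ around $I$, together with a path in $\mathcal G$ from $e^*\omega$ to a model germ. Its *core* is $e(I)$.

To perform *surgery* on $B$, apply Lemma 1, and then use Lemma 2 to cut the strip $\{h>0\}$ along $I$. The result $\omega_B$ is well defined up to $\approx$, and the construction works in families of pairs $(\omega,B)$. The symmetry $\zeta\mapsto-\zeta$ of the chart does not affect it.

Choose small forms $\mu_s$ for which $\{h_{\mu_s}=0\}$ passes through one non-degenerate saddle. The forms $\omega(\mu_s,k_s)$ then give a zero surface from $\omega$ to $\omega_B$, called the *trace*. It is $Z(\omega)\times[0,1]$ with one 1-handle attached.

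By Lemma 2(b), redrawing along the cocore undoes the surgery. So **the reverse of a surgery is a surgery**, with the reversed trace.

**Proposition 3.** *Let $p\neq q$ be points of $Z=Z(\omega)$. Attach an oriented 1-handle to $Z\times[0,1]$ at $(p,1)$ and $(q,1)$. Prescribe a homotopy class of arcs in $X$ from $p$ to $q$, and an extension of the spin structure over the handle.*

*There is a band from $p$ to $q$ whose core and trace realise these data. It is unique up to homotopy of bands and the symmetry $\zeta\mapsto-\zeta$. Its core can be taken in any neighbourhood of any arc in the given class. The same holds for finite systems of disjoint bands.*

*Proof.* **Germs.** The *symbol* of $\theta\in\mathcal G$ consists of its linear parts $L_0,L_1$ at the ends of $I$, and the path $\theta(t,0,0,0)/(t(1-t))$ of forms of positive square. By (1), the germs with a given symbol form a convex set.

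Every symbol is realised, continuously in the symbol, as follows. Put $\tilde\theta=\chi_0(t)L_0+\chi_1(t)L_1+c(t)$. Here the $\chi_i$ are cut-offs at the two ends, and the 2-form $c(t)$, which vanishes to second order there, supplies the required values on $I$. Take
$$\theta=dK\tilde\theta=\tilde\theta-Kd\tilde\theta .$$
The last term vanishes on $I\cup Z_0$, and to second order at the ends. So we may replace germs by symbols. Likewise we may replace charts by embedded arcs with frames.

**The ends.** A linear near-symplectic form vanishing on the $x$-axis has the shape $dx\wedge dQ+\iota_V\mathrm{vol}_3$. Here $Q$ is a quadratic form in $(t,y,z)$, and $V$ is a traceless linear vector field with $dQ(V)$ positive definite. For fixed $Q$ the possible $V$ form a convex set. This set is non-empty exactly when $Q$ is non-degenerate and indefinite.

Let $\mathcal E_p$ be the space of pairs consisting of:

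* an oriented frame at $p$ whose second vector is tangent to $Z$;
* a path of such linear forms from the pull-back of $\nabla\omega$ to the linear part of the model.

By the previous paragraph, $\mathcal E_p$ is homotopy equivalent to the stabiliser $SO(2,1)$ of $Q$. So it has two components, each homotopy equivalent to a circle.

In the model, $Q=-(ct^2+yz)$ with $c\neq0$. The map $\zeta\mapsto-\zeta$ exchanges the two halves of its light cone, and hence the two components of $\mathcal E_p$. The same holds for $\mathcal E_q$.

**The middle.** Let $X'$ be obtained from $X$ by replacing each point of $Z$ by its sphere of normal directions. Then $\pi_1X'=\pi_1X$, and a positive rescaling of $\omega$ extends to a non-degenerate form on the pull-back of $TX$ to $X'$.

Let $\mathcal F\to X'$ be the bundle of oriented frames together with a path of non-degenerate forms from this form, written in the frame, to $\beta_1$. Its fibre is homotopy equivalent to $U(2)$. The direction of the first frame vector defines maps $\mathcal E_p,\mathcal E_q\to\mathcal F$.

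A band is a path in $\mathcal F$ from $\mathcal E_p$ to $\mathcal E_q$ that covers an embedded arc and whose first frame vector is the velocity. These last two conditions do not affect the set of homotopy classes. Indeed, generic arcs and generic one-parameter families of arcs in a 4-manifold are embedded, and the sphere $S^3$ of directions is 2-connected. General position also keeps different bands disjoint.

**The count.** The kernel of $\pi_1\mathcal F\to\pi_1X$ is generated by $\pi_1U(2)$. We claim that it equals the image of $\pi_1\mathcal E_p$, and likewise for $q$.

The claim is unchanged by deforming $\nabla\omega_p$. So assume $\nabla\omega_p$ is invariant under the rotations of the normal 3-space about an axis. These rotations act on $\mathcal E_p$, and on the part of $\mathcal F$ over the normal sphere at $p$, which is connected. An orbit in $\mathcal E_p$ generates the fundamental group of its component. In $\mathcal F$, it is freely homotopic to an orbit over a pole of the sphere. That orbit rotates one symplectic 2-plane once and fixes its complement, so it generates $\pi_1U(2)$. This proves the claim.

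Hence each homotopy class of arcs carries exactly four homotopy classes of bands, indexed by $\pi_0\mathcal E_p\times\pi_0\mathcal E_q$. Modulo $\zeta\mapsto-\zeta$ there are two.

**Spin structures.** To pass from one of these two classes to the other, compose the chart with the *half twist*
$$(w,\zeta)\mapsto(w,e^{i\vartheta(t)}\zeta),$$
where $\vartheta$ goes from 0 to $\pi$ and is constant near the ends. This preserves the symbol of the model and changes the component at $q$ only.

Along the handle, the normal derivative of the section changes from $\mathrm{Re}(\zeta\,dw\wedge d\zeta)$ to $\mathrm{Re}(e^{-2i\vartheta}\zeta\,dw\wedge d\zeta)$. So the identification of the normal bundle of the trace with $E$ changes by one full rotation as we cross the handle. The two classes therefore give the two different extensions of the spin structure.

Finally, the existence argument applies within any neighbourhood of a given arc. ∎

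## 5. Surgery along a spin cobordism

A *history* is a finite sequence of deformations and surgeries of forms with non-empty zero sets. It is *exact* if its deformations are. Its *trace* is the composite zero surface.

Call a spin cobordism $W$ over $X$, starting at $Z(\omega)$, *admissible* if each component meets both ends. Two such cobordisms are *equivalent* if they differ by a spin diffeomorphism and a homotopy of the map to $X$, both relative to the incoming boundary.

**Proposition 4.** *Every admissible $W$ is equivalent to the trace of an exact history from $\omega$ to some form $\omega\cdot W$. Any history from $\omega$ with trace equivalent to $W$ ends at a form joined to $\omega\cdot W$ by a deformation. This deformation can be taken exact if the history is exact.*

*Proof.* An *arc system* on $W$ is the set of cores of a handle decomposition with only 1-handles, all attached to the incoming boundary. By Proposition 3, an arc system $\alpha$ determines a system of bands whose trace is equivalent to $W$. The result $\omega_\alpha$ of surgery on this system depends, up to $\approx$, only on the isotopy class of $\alpha$.

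*Every history can be rearranged as surgery on one system followed by a deformation.* A deformation carries bands with it: make the zero set constant by an isotopy, and add the resulting path of germs to the band. Since surgery works in families, a deformation followed by a surgery can be replaced by a surgery followed by a deformation.

Next, a surgery changes the form only in a thin neighbourhood of its core. Given a later band, slide its ends out of this neighbourhood, and use Proposition 3 to move the whole band out of it. It is then a band for the earlier form. Neither operation changes the equivalence class of the trace. This proves the assertion by induction.

*The form $\omega_\alpha$ does not depend on $\alpha$.* We use a theorem of Matveev and Sharko (see [M]). On a compact connected surface, Morse functions with given incoming and outgoing boundary and given numbers of critical points of each index form a connected space. Applied to functions without interior extrema, it shows that any two arc systems are related by isotopies and handle slides.

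To slide one arc over another, perform the surgery along the second arc first. The slide then moves an end of the first band along the new zero set, so it is a homotopy of bands. As above, the resulting band can be moved off the earlier surgery. By Proposition 3 it is then the band belonging to the slid arc.

So we may put $\omega\cdot W=\omega_\alpha$. ∎

**Proposition 5.** *If admissible cobordisms $W$ and $W'$ are spin bordant over $X$ relative to the boundary, then $\omega\cdot W\approx\omega\cdot W'$.*

*Proof.* Since $X$ is connected, we may take the 3-dimensional bordism to be connected. It then has a handle decomposition with only 1-handles and 2-handles. Its middle level is obtained from each of $W$ and $W'$ by adding tubes. So it suffices to treat a bordism consisting of one 1-handle.

Move the feet of this handle into the incoming collar $Z\times[0,1]$ of $W$. Then $W'=T\cup W$, where $T$ is the collar with a tube added. The bordism from the collar to $T$ is, up to rounding corners, $W_1\times[0,1]$, where $W_1$ is $Z\times[0,1]$ with one 2-dimensional 1-handle. Up to homotopy, its spin structure and its map to $X$ are pulled back from $W_1$.

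Thus $T$ is $W_1$ followed by its reverse. By Proposition 3, $W_1$ is the trace of a surgery. That surgery followed by its reverse is an exact history from $\omega$ to $\omega$ with trace $T$. Now apply Proposition 4. ∎

## 6. From self-dual paths to histories

### Births

Let $\omega$ be near-symplectic, possibly with empty zero set. Choose a chart at a point outside $Z(\omega)$, and a path of symplectic germs to a membrane germ with $h>0$. Apply Lemma 1 and draw a small circle. Call the result $\omega^\circ$.

The space of choices is connected, because $X\setminus Z(\omega)$ and $U(2)$ are connected. So $\omega^\circ$ is well defined up to $\approx$. A deformation of $\omega$ induces one of $\omega^\circ$ with the same cohomology classes.

If $Z(\omega)\ne\emptyset$, then $\omega^\circ$ is obtained from $\omega$ by a surgery, up to $\approx$. To see this, use Lemma 1 and Proposition 3 to produce a membrane chart around a point of $Z(\omega)$, and perform the birth nearby. The resulting drawing is also obtained by pushing out a finger of $\{h<0\}$ and pinching it off with a band. Lemma 2 gives the claim.

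### Perturbations

The next lemma is a 1-jet version of the transversality results of LeBrun and Honda [LB, H]. Its proof is the usual duality argument for Runge-type theorems. Call a 1-jet of a self-dual form *closed* if its exterior derivative vanishes at the point. The closed 1-jets at a point form a space of dimension $3+12-4=11$.

**Lemma 6.** *Let $g_s$ be a path of metrics, $S$ a finite set, and $U$ an open ball whose closure misses $S$. Any closed self-dual 1-jets at $S$ for $g_{s_0}$ are the jets of an exact form that is self-dual outside a compact subset of $U$. This form extends to a smooth family with the same self-duality property for $g_s$, with $s$ near $s_0$.*

*Proof.* Each closed 1-jet is the jet of a local closed self-dual form. For the Euclidean metric, use affine forms. For a general metric, rescale a small ball so that the metric is nearly Euclidean. The operator $d^-$ on the ball has a bounded right inverse in Hölder spaces, so its kernel varies continuously with the metric. Hence the jets of its solutions still fill 11 dimensions.

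Let $\ell$ be a functional on 1-jets at $S$ that kills every $d\alpha$ with $d^-\alpha$ compactly supported in $U$. Regard $\ell$ as a current. By Hodge theory there is an anti-self-dual current $\psi$ with $d^*\psi=d^*\ell$. Thus $\ell(d\alpha)=\psi(d^-\alpha)$ for all $\alpha$.

The image of $d^-$ is the orthogonal complement of the space $\mathcal H^-$ of harmonic anti-self-dual forms. So $\psi$ agrees on $U$ with an element of $\mathcal H^-$, which we subtract. Now $\psi$ is harmonic on the connected set $X\setminus S$ and vanishes on $U$. By unique continuation it is supported on $S$. Therefore $\ell$ kills every local closed self-dual form. This proves the first assertion.

For nearby $s$, project $d^-\alpha$ to the $g_s$-anti-self-dual forms. Add a small correction supported in $U$ to make it orthogonal to $\mathcal H^-_{g_s}$; this is possible by unique continuation. Then solve using the Green operator. ∎

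If $\omega_s$ is a self-dual path with no zeros on $\overline U$, adding a small multiple of such a family gives another self-dual path with the same classes.

**Proposition 7.** *If two near-symplectic forms with non-empty zero sets are joined by a self-dual path $\omega_s$, they are joined by a history. The history is exact if $[\omega_s]$ is constant.*

*Proof.* **General position.** The forms near the ends of the path are near-symplectic. Away from the ends, finitely many families from Lemma 6, cut off in $s$, span the closed 1-jets at every zero.

Let $\nabla\neq0$ be the derivative of a closed jet. Its rank is at least 2, since wedge product with a non-zero self-dual form is an isomorphism $\Lambda^1\to\Lambda^3$. For the same reason, any $\xi\otimes\beta$ can be made closed by adding a term $\xi'\otimes\beta'$ with $\beta'\in\operatorname{im}\nabla$. So closed derivatives surject onto $\mathrm{Hom}(\ker\nabla,\operatorname{coker}\nabla)$.

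By Sard's theorem, after a small perturbation the 1-jet of $\omega_s$ is nowhere zero on $X\times[0,1]$. It is also transverse to the strata on which the value is zero and the derivative has rank 3 or 2. The second stratum has codimension 5, so there are finitely many degenerate zeros. By Lemma 6 we may assume that they occur at different times.

Let $p$ be a degenerate zero of $\omega_*=\omega_{s_0}$. In suitable coordinates the linear part at $p$ is $\mathrm{Re}(F\,dw\wedge d\zeta)$ with $F$ real linear. Closedness makes $F$ complex linear, so we may assume the linear part is $\Omega$.

For a nearby self-dual form, write its Euclidean self-dual part as $\sum a_i\beta_i$. Transversality says that $a_1$, restricted to the surface $\{a_2=a_3=0\}$, has a unique non-degenerate critical point near $p$. It also says that the critical value $c$ has $\partial_sc\neq0$ along our path. A nearby self-dual form is near-symplectic near $p$ exactly when $c\ne0$.

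**Normal form.** Expand $\omega_*$ in a frame of its own bundle $\Lambda^+$, equal to $(\beta_i)$ at $p$. Use the last two coefficients as coordinates, and apply the Morse lemma to the first coefficient on $\{\zeta=0\}$. After a coordinate change tangent to the identity and a change of frame,
$$\omega_*=h\,b_1+y\,b_2-z\,b_3,\qquad b_i(p)=\beta_i,$$
where $h(w)$ is a non-degenerate quadratic form.

The membrane form with this $h$ and $\epsilon=1$ has the same shape, with frame
$$\beta_1,\qquad \beta_2+\tfrac12dh\wedge dz,\qquad\beta_3+\tfrac12dh\wedge dy .$$
Since $h,y,z$ are homogeneous, the radial primitive of the difference of the two forms is $\alpha=h\alpha_1+y\alpha_2-z\alpha_3$, with each $\alpha_i$ vanishing to second order at $p$.

Let $\chi$ be a cut-off at a small scale $\delta$. The forms $\omega_*+\tau\,d(\chi\alpha)$, $\tau\in[0,1]$, again have this shape, with frames $b_i+O(\delta)$. They make a self-dual path with constant zero set and $c=0$. It ends at a form $\omega'_*$ that is a membrane form near $p$.

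Take a 1-form $\mu_0$ on the $w$-plane, supported very near 0, with $d\mu_0=u\,dt\wedge dx$ and $u(0)=1$. With a cut-off $\chi(r)$ as in Lemma 2, the forms
$$\omega'_*+v\,d\big(\chi(r)(\mu_0+u\lambda)\big)$$
make a self-dual path for small $v$, with $\partial_vc>0$. For $v\ne0$ they represent $\omega'_*[h+vu]$.

**Comparison.** Start at a nearby $\omega_s$ with $c>0$. Go to $\omega_*$, then to $\omega'_*$, and then on to a small $v>0$. Along this self-dual path $c\ge0$, with equality exactly on the middle part.

Lemma 6 and a partition of unity give a family of exact perturbations, vanishing at the two ends, whose $\beta_1$-component at $p$ is positive along the middle part. Adding a small multiple makes $c>0$ throughout. We obtain a deformation from $\omega_s$ to $\omega'_*[h+vu]$. The side $c<0$ is treated in the same way.

By Lemma 2, crossing $s_0$ is therefore a surgery if $h$ is indefinite. If $h$ is definite, it is a birth or the reverse of a birth.

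**Removing births.** A maximal stretch of symplectic forms $\omega_s$ begins with a reverse birth and ends with a birth. Replace this stretch and these two events by the deformation $\omega_s^\circ$. Every remaining birth or reverse birth takes place in the presence of other zeros, so it is a surgery.

All modifications used were by exact forms. ∎

## 7. Keeping the cohomology class fixed

This section is needed only for the last sentences of Theorems A and B.

**Proposition 8.** *Let $\omega_0,\omega_1$ be near-symplectic forms in the same class $a$, with non-empty zero sets, joined by a deformation. Then they are joined by a self-dual path in the class $a$.*

*Proof.* **Step 1: a path that is symplectic near the 2-skeleton.** After an isotopy, the deformation has constant zero set $Z$. Let $\Sigma$ be the 2-skeleton of a triangulation, disjoint from $Z$.

By Gromov's theorem [EM], cohomologous symplectic forms on an open manifold that are homotopic through non-degenerate forms are homotopic through cohomologous symplectic forms. Apply this on $X\setminus Z$ to get a path $\omega_0+d\alpha_s$. Adding closed 1-forms, we may assume that $\alpha_0=0$ and that $\alpha_1$ is a global primitive of $\omega_1-\omega_0$. Patch $\alpha_s$ to $s\alpha_1$ near $Z$.

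This gives closed forms $\eta_s$ on $X$ in the class $a$, running from $\omega_0$ to $\omega_1$ and symplectic near $\Sigma$. Choose an open regular neighbourhood $U$ of $\Sigma$ so thin that every $\eta_s$ is symplectic on $\overline U$ and $\int_U\eta_s^2<a^2$. The set $Y=X\setminus\overline U$ is connected.

Call $|\xi^2|$ the *mass* of a form $\xi$, and let
$$\nu(\xi)=\int_X\max(-\xi^2,0)$$
be its negative mass. We consider paths from $\omega_0$ to $\omega_1$ of the form
$$\xi_s=\eta_{\tau(s)}+(\text{an exact form supported in }Y),$$
with $\tau(0)=0$ and $\tau(1)=1$. For each such form, all the negative mass lies in $Y$, and $Y$ carries more positive mass than negative mass.

Let $m$ be the infimum of $\max_s\nu(\xi_s)$ over these paths. We show that $m=0$.

**Step 2: cancelling two balls.** This step uses Hopf's degree theorem. Suppose $\xi$ has disjoint closed Darboux balls $D^\pm\subset Y$ of the same radius $c$, with $\pm\xi^2>0$ on $D^\pm$. Join corresponding boundary points by an arc $\gamma\subset Y$, and put $P=D^-\cup\gamma\cup D^+$. Map $P$ to the standard ball by the Darboux charts on $D^\pm$ and by a constant on $\gamma$.

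Collapse a thin tube onto $\gamma$, and then thin two-sided collars onto $\partial D^\pm$. This gives smooth maps $\phi_u$, supported near $P$, which are diffeomorphisms for $u<1$. The map $\phi_1$ sends a ball neighbourhood $T$ of $P$ onto $P$. Pulling back by $\phi_u$ does not change $\nu$.

On $T$ we have $\phi_1^*\xi=\Psi^*\omega_{\rm std}$, where $\Psi$ is the smooth composite of $\phi_1$ with the map above. The map $\Psi$ sends a collar of $\partial T$ to the boundary sphere, with degree $1-1=0$. So it agrees near $\partial T$ with a map $\Psi'$ from $T$ to the sphere. Interpolate linearly from $\Psi^*\omega_{\rm std}$ to $\Psi'^*\omega_{\rm std}$, whose square is zero.

The whole operation lowers $\nu$ by the mass of $D^-$. On the way it raises $\nu$ by at most $Cc^4$. The constant is universal, since $\Psi/c$ and $\Psi'/c$ can be fixed once and for all up to a diffeomorphism of $T$. The operation applies continuously to all closed forms that agree with $\xi$ on $D^\pm$.

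**Step 3: $m=0$.** Suppose $m>0$. For small $c$, Darboux balls of radius $c$ can be packed to fill a quarter of the mass of any given open symplectic region, using cubic lattices in Darboux charts.

Suppose an open subset of $Y$ carries mass at least $m/5$ of each sign. Choose pairs of tiny balls in it with total negative mass just over $m/100$, and cancel them one pair at a time. Call this a *descent*. It lowers $\nu$ by more than $m/100$ and raises it by less than $m/1000$ on the way. Its support can be taken to have mass less than $m/40$.

Take a path with $\nu(\xi_s)<m+m/1000$. By continuity and compactness, we can subdivide $[0,1]$ into intervals of two kinds.

* On the first kind, $\nu(\xi_s)<m/2$.
* On the second kind, $\nu(\xi_s)>m/3$, and there is one path of exact forms $\delta_u$, with $\delta_0=0$, coming from a descent at a nearby parameter value. For every $s$ in the interval, its support has $\xi_s$-mass less than $m/40$, and
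$$\nu(\xi_s+\delta_u)<\nu(\xi_s)+\tfrac m{1000},\qquad\nu(\xi_s+\delta_1)<\nu(\xi_s)-\tfrac m{100}.$$

On intervals of the second kind, replace $\xi_s$ by $\xi_s+\delta_1$. Where such an interval meets one of the first kind, join the pieces by the path $\xi_s+\delta_u$.

Suppose two intervals of the second kind, with paths $\delta_u$ and $\delta'_u$, meet at $s$. Outside both supports, $Y$ still carries mass greater than $m/5$ of each sign. Choose a third descent whose balls lie there. It applies to every form on the path from $\xi_s+\delta_1$ through $\xi_s$ to $\xi_s+\delta'_1$. Perform it at $\xi_s+\delta_1$, follow the descended path, and undo it at $\xi_s+\delta'_1$.

The new path has $\max\nu<m$, a contradiction. So $m=0$.

**Step 4: making the path self-dual.** Fix metrics $g^0_\tau$ making $\eta_\tau$ self-dual on $\overline U$, and on all of $X$ for $\tau=0,1$. Fix neighbourhoods $\Sigma\subset U''\Subset U'\Subset U$. Given $\delta>0$, take a path with $\nu(\xi_s)<\delta$.

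At a point, the infimum of $|\xi^-|^2\mathrm{vol}$ over all conformal structures is $\max(-\xi^2,0)$. This function on $SL_4/SO_4$ is geodesically convex, because $|\xi|^2$ is a non-negative combination of exponentials along each geodesic. So nearly optimal local choices can be patched. We obtain metrics $g_s$ with $\|\xi_s^-\|_{L^2}^2<2\delta$, equal to $g^0_{\tau(s)}$ on $U'$ and for $s=0,1$.

Let $\sigma_s$ be the self-dual part of the $g_s$-harmonic representative of $a$. The Hodge decomposition and the identity $\|d\alpha\|^2=2\|d^-\alpha\|^2$ give
$$\|\xi_s-\sigma_s\|^2_{L^2}\le2\|\xi_s^-\|_{L^2}^2<4\delta .$$

On $U'$ the difference $\xi_s-\sigma_s$ is closed and self-dual for a metric in a fixed compact family. By interior elliptic estimates, it tends to zero uniformly on $U''$ as $\delta\to0$. Since $\Sigma$ carries $H_2(X)$, the class $a-[\sigma_s]$ also tends to zero.

The map $H^2_c(U'')\to H^2(X)$ is onto. So we can correct the class of $\sigma_s$ by a small closed form supported in $U''$, depending linearly on $a-[\sigma_s]$. For small $\delta$, the corrected forms are non-degenerate on $U''$, and they are self-dual outside the support of the correction. They form the required path. ∎

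## 8. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* The implications (1)⇒(2)⇒(3) are immediate. Assume (3).

Choose metrics making $\omega_0$ and $\omega_1$ self-dual, and join them by a path. The self-dual harmonic forms make a vector bundle of rank $b^+$ over $[0,1]$. The hypothesis on the positive cone, which is automatic for $b^+>1$, gives a nowhere zero section from $\omega_0$ to $\omega_1$. This is a self-dual path.

Proposition 7 gives a history from $\omega_0$ to $\omega_1$. Its trace $W$ is a zero surface, so by (3) it is spin bordant to a union of cylinders $C$. The cobordism $C$ is equivalent to the trace of the constant deformation. By Propositions 4 and 5, $\omega_1$ is joined by a deformation to
$$\omega_0\cdot W\approx\omega_0\cdot C\approx\omega_0 .$$
This proves (1).

If the forms are cohomologous, Proposition 8 now supplies a self-dual path of constant class. Repeating the argument with that path gives an exact history, so $\omega_0\approx\omega_1$. ∎

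*Proof of Corollary C.* The spin structure of a zero circle depends only on its local model, hence on its parity. A circle created by a birth bounds a disc in a zero surface, and it is odd by Gompf's congruence. Non-bounding circles also occur, by Proposition 4. So odd circles are bounding and even circles are non-bounding. Starting from any near-symplectic form with non-empty zero set, Proposition 4 then realises every allowed pair $(e,o)$.

Take two forms with the same $(e,o)$, and join their zero sets by spin cylinders. The union of these cylinders with a zero surface defines a class in
$$\Omega_2^{spin}(X)=H_2(X;\mathbb Z)\oplus\mathbb Z/2,$$
where the second summand is the Arf invariant. By the Hurewicz theorem, we can kill the first component by changing the map on one cylinder.

If $e>0$, regluing the spin structure along a non-bounding circle changes the Arf invariant. So the class can be made zero, and Theorem B applies.

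If $e=0$, the Arf invariant equals that of the zero surface capped with discs. It is independent of choices and additive. By Proposition 4 it takes both values. By Theorem B it is the only obstruction. ∎

## 9. Proof of Theorem A

If (2) holds, then $A\cdot A$ is the number of base points, and the deformed form is positive on $A$. When $b^+=1$, a non-torsion class of non-negative square has constant sign on each component of the positive cone. This gives (1).

Now assume (1). We build one pencil in the class $A$ and modify it so as to realise a prescribed spin cobordism. Theorem B will then apply.

### 9.1 Moves

We temporarily allow indefinite cusps, modelled on $(t,\,x^3+tx+y^2-z^2)$. The folds and cusps form the *round locus*. Each fold arc in the base has a *higher* side, where the fibre has gained a handle, and a *lower* side. Cusps point to the lower side. We use the following standard moves.

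* **Unsinking** [L]. In a small ball, a cusp is replaced by a fold arc and a Lefschetz point on its higher side, with non-separating vanishing cycle.
* **Wrinkling** [L]. A Lefschetz point of either chirality is replaced by a small circle with three cusps, bounding a disc on its higher side.
* **Pushing** [BS, §3]. A Lefschetz value is moved across a fold from the lower side to the higher side.
* **Flip-and-slip** [B]. Suppose an embedded fold circle bounds a disc of regular values on its lower side. Two flips and a reordering of fold arcs, over a slightly larger disc, turn it into an embedded circle with four cusps bounding a disc on its higher side.
* **Cusp merging** (Levine; see [BH] and [BS, §3]). Let $\delta$ be an embedded arc of regular values joining the tips of two cusps. A curve over $\delta$ that joins the cusp points, and is standard near them, has a chart in which
$$f=(t,\ x^3+a(t)x+y^2-z^2),$$
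with $a>0$ between the cusps. Making $a$ negative in a thin neighbourhood of the curve removes both cusps and changes the round locus by a band sum.

All these moves can be made away from the base points. They are either supported near points or arcs, or they reorder critical values along gradient-like fields. Such fields can be chosen tangent to the exceptional sections of the blow-up.

### 9.2 The section of a pencil

Let $\varpi$ be an area form on $S^2$. Near each base point and Lefschetz point, use a cut-off to interpolate between $f^*\varpi$ and the Kähler form of a model chart. Call the resulting form $\eta_f$. It has $\eta_f^2\geq0$ and vanishes exactly on the round locus. Put $\sigma_f=\eta_f^+$.

Where $f=(t,g)$, the section $\sigma_f$ is identified with $(g_x,g_y,g_z)$. So it is transverse at folds and cusps. It stays transverse during a flip, where $g=x^4-sx^2+tx+y^2-z^2$. Thus pushing and flip-and-slip have cylindrical zero surfaces, and a cusp merge contributes one 1-handle.

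The form $\omega_f$ of [ADK, §7.1] is positive on the fibres, and is Kähler in model charts at the base and Lefschetz points. So we can arrange $\omega_f\wedge\eta_f\ge0$. Then $(1-u)\omega_f+u\eta_f$ is near-positive for $0\le u<1$. Hence $\omega_f^+$ and $\sigma_f$ are homotopic through transverse sections.

We need two facts about zero surfaces of moves.

**(i)** *Suppose the fibres over $\delta$ are connected and their fundamental groups surject onto $\pi_1X$. Then merges over $\delta$ realise every homotopy class of core, with either spin structure.*

Indeed, the joining curve can be changed by any loop in a fibre that avoids the base points. This gives all homotopy classes.

Between the cusps, $(t,g,y,z)$ are coordinates. So the half twist of $\zeta$ defines a fibre-preserving change of the model chart. Near the plane $\zeta=0$, the section $\sigma_f$ is a multiple of $g_x\beta_1+2\Omega$. As in Proposition 3, the half twist changes the spin structure on the handle.

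**(ii)** *An even number of unsinkings contributes nothing to the spin bordism class of the zero surface.*

Unsinking is one fixed modification inside a ball, and the round locus meets this ball in one arc both before and after. Oriented charts of the same type exist at every cusp, since the model has symmetries reversing the orientation of the source or of the target.

So the zero surface of an unsinking is a product, with one disc replaced by a fixed spin surface having one boundary circle and mapping into the ball. Up to bordism, this adds a fixed element of $\Omega_2^{spin}(pt)=\mathbb Z/2$. An even number of copies cancel.

### 9.3 An initial pencil

Gay and Kirby [GK, Theorem 1.1 and Addendum] construct a broken achiral Lefschetz pencil having any given closed surface of non-negative square as a fibre. Apply this to a connected surface representing $A$, and wrinkle the achiral points. If the round locus is empty, create a circle by the birth move of [L].

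By [BS, Theorem 1.1], applied away from the base points as for their Theorem 1.3, we can make all fibres connected and the round locus one circle with embedded image.

We next make all vanishing cycles non-separating. Unsink the cusps, push all Lefschetz points to the higher side, and wrinkle them. Apply flip-and-slip to the original circle. The round image now consists of circles with cusps, bounding disjoint discs on their higher sides. Merge them in a chain into one embedded circle, and unsink all cusps. Call the result $f_0$.

All Lefschetz points of $f_0$ lie on the higher side. So the blow-up of $X$ at the base points is obtained from a neighbourhood of a higher fibre by adding handles of index at least 2. Hence the higher fibre surjects onto $\pi_1X$. This property passes from the lower side of any fold to its higher side.

In $f_0$, and in the pencils constructed below, regular fibres are connected and vanishing cycles are non-separating. So each fibre has just one component in the sense of [ADK]. As $A$ is not torsion, $\omega_f$ exists. As $\omega_f(A)>0$, condition (1) puts $[\omega_f]$ and $[\omega]$ in the same component of the positive cone.

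### 9.4 Realising the cobordism

Take a zero surface from $\sigma_{f_0}$ to $\omega^+$, and add tubes to make it connected. Call it $W$. It is a spin cobordism over $X$ from one circle to $Z$. Decompose it into:

* blocks, each consisting of a splitting handle followed by a joining handle;
* further splitting handles, each attached to one of the two circles created by the previous one.

Apply flip-and-slip to $f_0$. The round image is now one embedded circle with cusps, and all regular fibres surject onto $\pi_1X$. We call the higher side the inside.

We realise the handles of $W$ in order. At each step we slide the feet of the handle to the chosen cusps, and use (i) to match its homotopy class and spin structure.

*A splitting handle.* Merge two adjacent cusps of the innermost circle, along an arc running just outside the fold arc between them. This splits off a small inner circle that bounds a disc of regular values on its lower side. Apply flip-and-slip to that circle. The circles are again nested, with higher sides inward, and the innermost one has cusps. By choosing how to slide the feet, we can make either of the two new boundary circles the inner one.

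*A joining handle.* At this stage there are exactly two circles. Unsink the cusps of the outer one, push all Lefschetz points off its lower disc, and apply flip-and-slip to it. The two circles now bound disjoint discs on their higher sides. Merge a cusp of one with a cusp of the other. We again have one embedded circle with cusps.

All fibres stay connected, and all regular fibres continue to surject onto $\pi_1X$. When every handle has been realised, unsink the remaining cusps. We get a pencil $f_1$ in the class $A$, with connected fibres and with fold image as described in Theorem A.

Between $f_0$ and $f_1$, flips create cusps in pairs and merges remove them in pairs. So the number of unsinkings is even. By (ii), a zero surface from $\sigma_{f_0}$ to $\sigma_{f_1}$ is spin bordant to a cobordism $W'$ equivalent to $W$.

A zero surface from $\sigma_{f_1}$ to $\omega^+$ is then bordant to the reverse of $W'$ followed by $W$. The equivalence gives a map $W\times[0,1]\to X$, which is a spin bordism from this union to a union of cylinders.

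By Theorem B, there is a deformation from $\omega$ to $\omega_{f_1}$. Its zero sets move by an ambient isotopy. Pulling back the deformation and $f_1$ by this isotopy makes the zero set and the fold locus equal to $Z$. This proves (2).

Finally, suppose $A$ is dual to a positive multiple of $[\omega]$. Then $A\cdot A>0$, so the single component of each fibre contains base points. We may therefore take $[\omega_{f_1}]$ dual to $A$, and rescale so that $[\omega_{f_1}]=[\omega]$. The last sentence of Theorem B makes the deformation exact. ∎
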